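\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\vec F}
\newcommand{\dn}{\operatorname{d}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title[Bounds for classical partition results]{Bounds of fixed tower height for the theorems of Folkman, Rado and Deuber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deuber's theorem on $(m,p,c)$-sets unifies the linear partition theorems of Schur, van der Waerden, Folkman and Rado. We show that it holds with a bound which, in all parameters at once, is a tower of exponentials of fixed height. In particular, if $N\geq\exp\exp\big(r^{2^{2^{k+11}}}\big)$, then every $r$-coloring of $\{1,\dots,N\}$ admits $k$ numbers whose subset sums all have one color. This replaces Taylor's bound from 1981, a tower whose height grows linearly with $k$.

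We also obtain a bound of the same form for every partition regular system of linear equations. It is polynomial in the size of the coefficients, with an exponent depending only on the numbers of unknowns and colors.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to bound how far one must go in $\N$ before the partition theorems of Folkman, Rado and Deuber take effect. We first recall these theorems and what is known about the bounds in them. Throughout, $[X]$ denotes the set of positive integers not exceeding $X$.

Schur's theorem provides a monochromatic triple $\{x,y,x+y\}$ in any finite coloring of $\N$. Folkman's theorem extends it to any number of summands. For a finite set $A\subset\N$, let $FS(A)$ be the set of sums of the nonempty subsets of $A$.

\begin{theorem}[Folkman, see \cite{GRS}]
For all $k,r\in\N$ there is a least integer $N=F(k,r)$ such that every $r$-coloring of $[N]$ admits a $k$-element set $A$ for which $FS(A)$ is a monochromatic subset of $[N]$.
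\end{theorem}

Both this result and van der Waerden's theorem follow from Rado's characterization \cite{Rado} of the partition regular systems of linear equations. Deuber \cite{Deuber} later found a single family of configurations which accounts for all such systems.

\begin{definition}
Let $m,p,c\in\N$. The $(m,p,c)$-set generated by ${\bf s}=(s_0,\dots,s_m)\in\N^{m+1}$ consists of the numbers
$$a_0s_0+\dots+a_{j-1}s_{j-1}+cs_j,\qquad 0\leq j\leq m,\quad a_0,\dots,a_{j-1}\in\{-p,\dots,p\}.$$
\end{definition}

\begin{theorem}[Deuber]\label{thm_deuber}
For all $m,p,c,r\in\N$ there is $N$ such that every $r$-coloring of $[N]$ contains a monochromatic $(m,p,c)$-set.
\end{theorem}

Bergelson, Johnson and Moreira \cite{BJM} extended Theorem \ref{thm_deuber} to polynomial and multidimensional configurations, which they call shapes. Their ultrafilter proof gives no bounds. Their combinatorial proof, like Deuber's, repeatedly applies a Ramsey theorem to the output of the previous application. The number of exponentials in such a bound grows with the number of generators.

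For van der Waerden's theorem, Gowers \cite{Gowers} proved that five exponentials suffice, whatever the length of the progression. For Folkman's theorem the best upper bound we know of in the literature is that of Taylor \cite{Taylor}, a tower whose height is linear in $k$. In the other direction, Balogh, Eberhard, Narayanan, Treglown and Wagner \cite{BENTW}, improving on Erd\H os and Spencer \cite{ES}, showed that $F(k,2)\geq2^{2^{k-1}/k}$. Our first result rules out tower-type growth.

\begin{theorem}\label{thm_introfolkman}
For all $k,r\geq2$,
$$F(k,r)\leq\exp\exp\Big(r^{2^{2^{k+11}}}\Big).$$
\end{theorem}

Thus every $2$-coloring of $[N]$ contains a monochromatic $FS(A)$ with $|A|$ at least the fifth iterated binary logarithm of $N$, up to an additive constant. Taylor's bound gives $|A|$ of order $\log^*N$. Bounds of the same form hold for Deuber's and Rado's theorems.

\begin{theorem}\label{thm_introdeuber}
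Let $m,p,c\in\N$ and $r\geq2$. Every $r$-coloring of $[N]$ contains a monochromatic $(m,p,c)$-set, provided that
$$N\geq\big(2\max(p,c)\big)^{\exp\big(r^{2^{2^{2pm+12}}}\big)}.$$
\end{theorem}

\begin{theorem}\label{thm_introrado}
Let $A{\bf x}={\bf 0}$ be a partition regular system in $n\geq2$ unknowns, with integer coefficients of absolute value at most $h\in\N$. Let $r\geq2$ and
$$N\geq(2h)^{\exp\big(r^{2^{2^{n+11}}}\big)}.$$
Then every $r$-coloring of $[N]$ contains a monochromatic solution in which $x_i\neq x_j$, unless $x_i=x_j$ holds for all rational solutions.
\end{theorem}

For fixed $n$ and $r$ this bound is polynomial in $h$. The exponent has to grow with $r$: for $h\geq2$, coloring $x\in[h^r-1]$ by $\lfloor\log_hx\rfloor$ leaves no monochromatic solution of $x-y=hz$.

The closest earlier results are those of Sanders and of Chapman and Prendiville. Sanders \cite{Sanders} proved the bound $\exp\exp(r^{C_A})$ for each fixed partition regular system $A$, with the dependence of $C_A$ on $A$ left unspecified. Chapman and Prendiville \cite{CP} obtained a bound with five exponentials for Brauer's theorem, which is the case $m=c=1$ of Theorem \ref{thm_deuber}. Better dependence on $r$ is known for single equations \cite{CS,Sanders26}.

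From \cite{Sanders,CP} we take the strategy of tracking the largest density of each color on a family of progressions, and of raising it with Gowers's local inverse theorem. The use of one progression for each generator is also in \cite{Sanders}. We do not know whether a bound of fixed height can be extracted from the argument there.

Our contribution is uniformity in the system. We choose the progressions in a single pass, with no induction on the configuration, so that none admits a density increment down to one common scale (Section \ref{section_nested}). The whole configuration is then counted at that scale (Section \ref{section_count}). As a result, the precision required of the inverse theorem does not deteriorate from one generator to the next, and it is independent of the size of the coefficients.

We fall short of the true order of $F(k,2)$, since three exponentials separate Theorem \ref{thm_introfolkman} from the lower bound. We also treat only linear shapes over $\Z$. The polynomial and multidimensional shapes of \cite{BJM}, and the version of Folkman's theorem for disjoint unions, are not covered.

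Section \ref{section_prelim} collects the background. Section \ref{section_statements} states the general theorem and derives Theorems \ref{thm_introfolkman} and \ref{thm_introdeuber} from it. The general theorem is proved in Sections \ref{section_nested} and \ref{section_count}, and Theorem \ref{thm_introrado} in Section \ref{section_rado}.

\section{Preliminaries}\label{section_prelim}

\subsection{Progressions}
A \emph{progression} is a finite nonempty arithmetic progression in $\Z$. Its \emph{step} is its positive common difference, and its \emph{diameter} is the difference between its largest and smallest terms. We write $D\cdot[X]=\{Dn:n\in[X]\}$. The density of a set $C\subset\Z$ on a progression $Q$ is
$$\dn(C,Q)=\frac{|C\cap Q|}{|Q|}.$$

\subsection{Uniformity norms}
Let $M$ be a prime, and identify $[M]$ with $\Z/M\Z$. For $w\geq2$ and $f:[M]\to\R$, the Gowers norm is given by
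$$\|f\|_{U^w}^{2^w}=\E_{x\in\Z/M\Z}\;\E_{{\bf h}\in(\Z/M\Z)^w}\prod_{\omega\in\{0,1\}^w}f(x+\omega\cdot{\bf h}).$$
We use the following form of the generalized von Neumann inequality.

\begin{lemma}\label{lemma_cs}
Let $M\geq w\geq2$ and $K=\lfloor M/w\rfloor$. Let $b_1,\dots,b_w:[K]^w\to[-1,1]$, where $b_i$ does not depend on the $i$-th variable. Then for every $f:[M]\to\R$,
$$\Big|\E_{{\bf t}\in[K]^w}f(t_1+\dots+t_w)\prod_{i=1}^wb_i({\bf t})\Big|\leq(2w)^w\|f\|_{U^w}.$$
\end{lemma}

\begin{proof}
View $b_i$ as a function of the variables other than $t_i$, and extend it by zero to $(\Z/M\Z)^{w-1}$. Since $w\geq2$, the product of the extensions vanishes outside $[K]^w$. The average in question is therefore $(M/K)^w\leq(2w)^w$ times the corresponding average over $(\Z/M\Z)^w$. Applying the Cauchy--Schwarz inequality in $t_1,\dots,t_w$ in turn removes $b_1,\dots,b_w$. It bounds the $2^w$-th power of the latter average by
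$$\E_{{\bf t}^{(0)},{\bf t}^{(1)}}\prod_{\omega\in\{0,1\}^w}f\big(t_1^{(\omega_1)}+\dots+t_w^{(\omega_w)}\big)=\|f\|_{U^w}^{2^w}.\qedhere$$
\end{proof}

\subsection{Some results we use}
Apart from Rado's theorem in Section \ref{section_rado}, the one substantial result we quote is the following. In the terminology of \cite{Gowers}, its hypothesis says that $A$ is not $\delta$-uniform of degree $w-1$.

\begin{theorem}[Gowers {\cite[Theorem 18.1]{Gowers}}]\label{thm_gowers}
Let $w\geq2$, $0<\delta\leq1/2$ and $\gamma=\delta^{2^{2^{w+9}}}$. Let $M$ be prime, $A\subset\Z/M\Z$ and $f=1_A-|A|/M$. If $\|f\|_{U^w}^{2^w}>\delta$, then $\Z/M\Z$ can be partitioned into at most $M^{1-\gamma}$ progressions modulo $M$, say $P_1,P_2,\dots$, such that
$$\sum_i\Big|\sum_{x\in P_i}f(x)\Big|\geq\gamma M.$$
\end{theorem}

We need a standard consequence of it for progressions in $\Z$.

\begin{corollary}\label{cor_gowers}
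Let $w,\delta,\gamma,M$ be as in Theorem \ref{thm_gowers}, with $M^{\gamma/4}\geq12/\gamma$. Let $A\subset[M]$ have density $\beta$. Suppose that $\dn(A,R)<\beta+\gamma/4$ for every progression $R\subset[M]$ with at least $M^{\gamma/4}$ terms. Then $\|1_A-\beta\|_{U^w}^{2^w}\leq\delta$.
\end{corollary}

\begin{proof}
We first show that a progression modulo $M$ with $n\geq2$ terms and step $a$ splits into at most $3\sqrt n$ progressions in $[M]$. By Dirichlet's theorem there is $q\in[\sqrt n]$ with $qa\equiv b\pmod M$ and $0<|b|\leq M/\sqrt n$. Sorting the terms by their index modulo $q$ gives $q$ progressions modulo $M$ of step $b$. If one of these has $n'$ terms, its lift to $\Z$ meets at most $n'|b|/M+2$ of the intervals $[M]+jM$. The total number of pieces is thus at most $n|b|/M+2q\leq3\sqrt n$.

Suppose the conclusion fails. Split each $P_i$ from Theorem \ref{thm_gowers} in this way. By the Cauchy--Schwarz inequality we obtain a partition of $[M]$ into at most $3M^{1-\gamma/2}$ progressions $R$, and $\sum_R|\sum_Rf|\geq\gamma M$ still holds. As $f$ has mean zero, the positive sums $\sum_Rf$ add up to at least $\gamma M/2$. The progressions with fewer than $M^{\gamma/4}$ terms contribute at most $3M^{1-\gamma/4}\leq\gamma M/4$. By hypothesis the others contribute less than $\gamma M/4$, a contradiction.
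\end{proof}

\section{Precise formulations of main results}\label{section_statements}

We work with the linear case over $\Z$ of the shapes introduced in \cite{BJM}.

\begin{definition}
A \emph{linear shape} is a triple $(m,\F,c)$, where $m,c\in\N$, $\F=(F_1,\dots,F_m)$, and each $F_j$ is a finite nonempty set of homomorphisms $\Z^j\to\Z$. Its \emph{forms} are the following functions of ${\bf s}=(s_0,\dots,s_m)$:
$$cs_0\qquad\text{and}\qquad f(s_0,\dots,s_{j-1})+cs_j\quad(1\leq j\leq m,\ f\in F_j).$$
The forms whose last term is $cs_j$ make up \emph{line $j$}. The \emph{size} of the shape is the number of its forms. Its \emph{height} is the largest absolute value of a coefficient of a form.
\end{definition}

A shape has size at least $m+1$ and height at least $c$. The next notion is a variant of the complexity of Green and Tao \cite{GT}.

\begin{definition}\label{def_complexity}
Let $w\geq2$. A linear shape of height $H$ has \emph{complexity at most $w$} if, for each form $\psi$, there are $v_1,\dots,v_w\in\{-H,\dots,H\}^{m+1}$ such that $\psi(v_i)\neq0$ for all $i$, while every other form vanishes at some $v_i$.
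\end{definition}

\begin{lemma}\label{lemma_complexity}
\leavevmode
\begin{enumerate}
\item A linear shape of size $d$ has complexity at most $\max(2,d-1)$.
\item Suppose that all coefficients of all maps in $F_1,\dots,F_m$ lie in a set $B\ni0$ with $|B|\geq2$. Then the complexity is at most $1+m(|B|-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_0,\dots,e_m$ be the standard basis. Let $\psi$ be on line $j$, with coefficients $a_0,\dots,a_{j-1},c$, and let $\psi'\neq\psi$ be on line $j'$. We find $v$ with $\psi'(v)=0\neq\psi(v)$.
\begin{itemize}
\item If $\psi'$ does not involve $s_j$, take $v=e_j$. Then $\psi(v)=c$.
\item If $j'=j$, there is $i<j$ such that the coefficient $b$ of $s_i$ in $\psi'$ differs from $a_i$. Take $v=ce_i-be_j$. Then $\psi(v)=c(a_i-b)$.
\item If $j'>j$ and the coefficient $b$ of $s_j$ in $\psi'$ is nonzero, take $v=ce_j-be_{j'}$. Then $\psi(v)=c^2$.
\end{itemize}
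Using one vector for each $\psi'$, with repetitions if needed, gives (1). For (2), the vectors used are $e_j$ and at most $|B|-1$ more for each index other than $j$.
\end{proof}

Here is the main theorem.

\begin{theorem}\label{thm_main}
Let $r\geq2$, and consider a linear shape of size $d$, height $H$ and complexity at most $w$. Suppose that
$$N\geq(2H)^{\exp\big(r^{d^2\,2^{2^{w+10}}}\big)}.$$
Then for every $r$-coloring of $[N]$ there is ${\bf s}\in\N^{m+1}$ at which the $d$ forms take distinct values, all in $[N]$ and all of the same color.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm_introfolkman}]
Take $m=k-1$ and $c=1$, and let $F_j$ consist of all maps with coefficients in $\{0,1\}$. The forms are the $2^k-1$ nonempty subset sums of $s_0,\dots,s_{k-1}$. The height is $1$, and by Lemma \ref{lemma_complexity} the complexity is at most $k$. Now apply Theorem \ref{thm_main}, noting that $4^k2^{2^{k+10}}\leq2^{2^{k+11}}$.
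\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_introdeuber}]
Let $F_j$ consist of all maps with coefficients in $\{-p,\dots,p\}$. The height is $\max(p,c)$ and the complexity is at most $w=2pm+1$. The size is at most $2(2p+1)^m\leq2^w$. Apply Theorem \ref{thm_main}, noting that $4^w2^{2^{w+10}}\leq2^{2^{2pm+12}}$.
\end{proof}

\section{Nested progressions without density increments}\label{section_nested}

The first lemma finds one scale at which no color can become much denser.

\begin{lemma}\label{lemma_scale}
Let $C_1,\dots,C_r\subset\N$, and let $P=E\cdot[X]$ with integers $E\geq1$ and $X\geq2$. Let $\kappa,\eps\in(0,1)$ and $T=\lfloor r/\eps\rfloor$. Then there are a multiple $D$ of $E$, an integer $L\geq X^{\kappa^T}$ with $DL\leq EX$, and progressions $Q^{(1)},\dots,Q^{(r)}\subset P$, each of step $D$ and with at least $L$ terms, such that for every $i\in[r]$:
\begin{enumerate}
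\item $\dn(C_i,Q^{(i)})\geq\dn(C_i,D\cdot[L])$;
\item $\dn(C_i,R)\leq\dn(C_i,Q^{(i)})+\eps$ for every progression $R\subset P$ with step divisible by $D$, at least $L^\kappa$ terms, and diameter at most $DL/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider pairs of integers $(D,L)$ with $E\mid D$, $L\geq2$ and $DL\leq EX$. For such a pair, let $\Delta_i(D,L)$ be the largest density of $C_i$ on a progression in $P$ of step $D$ with at least $L$ terms. Let $Q^{(i)}$ attain it. Since $D\cdot[L]$ is such a progression, (1) holds for every pair.

Begin with $(D,L)=(E,X)$. Suppose that (2) fails for a color $i$ and a progression $R$ of step $qD$. Put $L'=\lceil L^\kappa\rceil\geq2$. Then
$$qL'\leq q|R|\leq2q(|R|-1)\leq L.$$
Hence $(qD,L')$ is an allowed pair, and $R$ shows that $\Delta_i(qD,L')>\Delta_i(D,L)+\eps$. Moreover, a progression of step $D$ with at least $L$ terms splits into $q$ progressions of step $qD$, each with at least $L'$ terms. So $\Delta_{i'}(qD,L')\geq\Delta_{i'}(D,L)$ for every color $i'$.

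Replace $(D,L)$ by $(qD,L')$. This raises $\sum_i\Delta_i$ by more than $\eps$. That sum lies in $[0,r]$, so the process stops after at most $T$ replacements. Then (2) holds and $L\geq X^{\kappa^T}$.
\end{proof}

For the rest of this section and the next, fix a shape and a coloring $[N]=C_1\cup\dots\cup C_r$ as in Theorem \ref{thm_main}. Put
\begin{gather*}
G=2^{2^{w+9}},\qquad\rho=r^{-2dw^2},\qquad\delta=\rho^{2^w},\qquad\gamma=\delta^G,\qquad\Gamma=1/\gamma,\\
\eps=\gamma^2/100,\qquad T=\lfloor r/\eps\rfloor,\qquad\kappa_j=(\gamma/8)^{(T+2)^j},\qquad\ell=(2H)^{\Gamma^2}.
\end{gather*}
Only $\ell$ depends on $H$. Note that $\Gamma\geq r^{Gdw}$.

We record two numerical facts. First, $T+2\leq\Gamma^3$, $\gamma/8\geq\Gamma^{-2}$ and $m+1\leq d$. Together with $8w^22^w\leq G$, these give
$$\frac{\Gamma^2}{\kappa_{m+1}}\leq\Gamma^{2+2\Gamma^{3d}}\leq\exp\big(\Gamma^{4d}\big)=\exp\big(r^{8d^2w^22^wG}\big)\leq\exp\big(r^{d^2G^2}\big).$$
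Since $G^2=2^{2^{w+10}}$, the hypothesis on $N$ implies
\begin{equation}\label{eq_ell}
N^{\kappa_{m+1}}\geq\ell.
\end{equation}
Second, $800\,\Gamma^2d^{w+1}H^{2w+2}\leq\Gamma^5H^\Gamma\leq(2H)^\Gamma\leq\sqrt\ell$. This can be written as
\begin{equation}\label{eq_small}
8(dH^2)^{w+1}\leq\eps\sqrt\ell.
\end{equation}

We now apply Lemma \ref{lemma_scale} once for each generator. The exponents $\kappa_j$ decrease fast enough that each application already covers the scale reached by the last one.

\begin{proposition}\label{prop_nested}
There are a color class $C$ and, for $0\leq j\leq m$, integers $D_j,L_j$ and progressions $Q_j\subset c\N$ with the following properties.
\begin{enumerate}
\item[(a)] $Q_j$ has step $D_j$ and at least $L_j$ terms, and $L_j\geq\ell$.
\item[(b)] If $i<j$, then $D_j\mid D_i$, $D_iL_i\leq D_jL_j$ and $Q_i\subset cD_j\cdot[2\sqrt{L_j}]$.
\item[(c)] The density $\beta_j=\dn(C,Q_j)$ is at least $1/(2r)$.
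\item[(d)] $\dn(C,R)\leq\beta_j+\eps$ for every progression $R\subset Q_j$ with at least $L_0^{\gamma/8}$ terms and diameter at most $D_jL_j/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P_m=c\cdot[N/c]$, which has at least $\sqrt N$ terms. For $j=m,m-1,\dots,0$ in turn, apply Lemma \ref{lemma_scale} to $P_j$ with $\kappa=\kappa_j$. This yields $D_j$, $L_j$ and progressions $Q_j^{(1)},\dots,Q_j^{(r)}$. If $j\geq1$, continue with
$$P_{j-1}=cD_j\cdot\big[\lceil\sqrt{L_j}\,\rceil\big].$$
We have $L_m\geq N^{\kappa_m^T/2}$ and $L_{j-1}\geq L_j^{\kappa_{j-1}^T/2}$. Since $\kappa_j=\kappa_{j-1}^{T+2}$ and every $\kappa_j$ is at most $1/2$, it follows from (\ref{eq_ell}) that
\begin{equation}\label{eq_chain}
L_0^{\kappa_0}\geq L_1^{\kappa_1}\geq\dots\geq L_m^{\kappa_m}\geq N^{\kappa_{m+1}}\geq\ell.
\end{equation}
In particular $L_j\geq\ell\geq16c^2$ at every stage. Therefore, for $j\geq1$,
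\begin{equation}\label{eq_inside}
\max P_{j-1}\leq2cD_j\sqrt{L_j}\leq\tfrac12D_jL_j,
\end{equation}
and so $P_{j-1}\subset D_j\cdot[L_j]\subset P_j$.

Some color class $C=C_{i_0}$ has density at least $1/r$ on $D_0\cdot[L_0]\subset[N]$. Put $Q_j=Q_j^{(i_0)}$ for every $j$. Property (a) holds by construction. For $i<j$, both $Q_i$ and $D_i\cdot[L_i]$ lie in $P_i\subset P_{j-1}$. Together with (\ref{eq_inside}), this gives (b). Property (d) follows from part (2) of Lemma \ref{lemma_scale}, because $L_0^{\gamma/8}=L_0^{\kappa_0}\geq L_j^{\kappa_j}$ by (\ref{eq_chain}).

It remains to prove (c). Part (1) of the lemma gives $\beta_0\geq1/r$. Let $j\geq1$. The progression $Q_0$ lies in $P_j$, and its step is divisible by $D_j$. It has at least $L_0\geq L_j^{\kappa_j}$ terms, and by (\ref{eq_inside}) its diameter is at most $D_jL_j/2$. Applying part (2) of the lemma at stage $j$ with $R=Q_0$, we get $\beta_j\geq\beta_0-\eps\geq1/(2r)$.
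\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{section_count}

Keep the notation of Proposition \ref{prop_nested}. Choose $s_0,\dots,s_m\in\N$ independently at random, with $cs_j$ uniformly distributed on $Q_j$. We show that the forms on line $j$ land in $C$ almost as if they did so independently, each with probability $\beta_j$.

\begin{lemma}\label{lemma_count}
Let $\psi$ be a form on line $j$. For every other form $\psi'$, let $g_{\psi'}:\Z\to[0,1]$. Then
$$\Big|\E_{\bf s}\big(1_C(\psi({\bf s}))-\beta_j\big)\prod_{\psi'\neq\psi}g_{\psi'}(\psi'({\bf s}))\Big|\leq2(2w)^w\rho.$$
\end{lemma}

\begin{proof}
Call the expectation $\Lambda$. Let $v_1,\dots,v_w$ be the vectors given for $\psi$ by Definition \ref{def_complexity}. After changing signs, we may assume that $q_i=\psi(v_i)$ is positive. Then $q_i\leq dH^2$. Put
$$q=q_1\cdots q_w\leq(dH^2)^w,\qquad u_i=(q/q_i)v_i.$$
Thus $\psi(u_i)=q$ for all $i$, and the entries of $u_i$ have absolute value at most $qH$. Choose a prime $M$ with $\sqrt{L_0}\leq M\leq2\sqrt{L_0}$, and let $K=\lfloor M/w\rfloor$. For $x\in\Z$ put
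$$R(x)=x+qD_0\cdot[M],\qquad\beta(x)=\dn(C,R(x)).$$
By (\ref{eq_small}) and (b),
\begin{equation}\label{eq_window}
qD_0M\leq\tfrac\eps4D_0L_0\leq\tfrac\eps4D_jL_j.
\end{equation}

\emph{Step 1: passing to the windows $R(x)$.}
For ${\bf t}\in[K]^w$, replace ${\bf s}$ by ${\bf s}+D_0\sum_it_iu_i$. Each coordinate $s_l$ moves by a multiple of $D_0$ of size at most $D_0MqH$. It is uniformly distributed on a progression with at least $L_l$ terms, whose step $D_l/c$ divides $D_0$. So the expectation of any function bounded by $1$ changes by at most
$$\sum_{l=0}^m\frac{2cD_0MqH}{D_lL_l}\leq\frac{4dH^2q}{\sqrt{L_0}}\leq\eps.$$
Here we used (b) and (\ref{eq_small}).

Each form $\psi'\neq\psi$ vanishes at some $u_i$, and its shifted value then does not depend on $t_i$. Average over ${\bf t}$ and group the factors $g_{\psi'}$ accordingly. Writing $x=\psi({\bf s})$, we obtain
\begin{equation}\label{eq_local}
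|\Lambda|\leq\eps+\E_{\bf s}\Big|\E_{{\bf t}\in[K]^w}\Big(1_C\big(x+qD_0(t_1+\dots+t_w)\big)-\beta_j\Big)\prod_{i=1}^wb_{{\bf s},i}({\bf t})\Big|,
\end{equation}
where $b_{{\bf s},i}$ takes values in $[0,1]$ and does not depend on $t_i$.

\emph{Step 2: most windows have nearly maximal density.}
Call $x$ \emph{good} if $R(x)\subset Q_j$ and $\beta(x)\geq\beta_j-\gamma/8$. We claim that $x=\psi({\bf s})$ is good with probability at least $1-\gamma/4$.

Fix $s_0,\dots,s_{j-1}$ and write $x=z+y$, where $z=cs_j$ is uniform on $Q_j$. By (b) and (\ref{eq_small}), $y$ is a multiple of $D_j$ and
$$|y|\leq2dHD_j\sqrt{L_j}\leq\tfrac\eps4D_jL_j.$$
Combined with (\ref{eq_window}), this shows that for each $n\in[M]$ the number $y+qD_0n$ is a multiple of $D_j$ of size at most $\frac\eps2D_jL_j$. Two things follow. First, the event $\mathcal I$ that $R(x)\subset Q_j$ has probability at least $1-\eps$. Second, each point $x+qD_0n$ lies in $C$ with probability at least $\beta_j-\eps/2$, so that $\E\,\beta(x)\geq\beta_j-\eps/2$.

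Let $Y=\beta_j+\eps-\beta(x)$. Then $Y\geq-1$ always. On $\mathcal I$ we have $Y\geq0$, by (d) and (\ref{eq_window}). Hence $\E(Y1_{\mathcal I})\leq\E Y+\eps\leq3\eps$. By Markov's inequality, $x$ fails to be good with probability at most $\eps+24\eps/\gamma\leq\gamma/4$. This proves the claim.

\emph{Step 3: $C$ is uniform on good windows.}
Let $x$ be good, and put $A=\{n\in[M]:x+qD_0n\in C\}$. This set has density $\beta(x)$. We have
$$M^{\gamma/4}\geq L_0^{\gamma/8}\geq2^{\Gamma/8}\geq12/\gamma.$$
By (d) and (\ref{eq_window}), the density of $A$ on any progression in $[M]$ with at least $M^{\gamma/4}$ terms is at most $\beta_j+\eps$, which is less than $\beta(x)+\gamma/4$. Corollary \ref{cor_gowers} now gives
$$\|1_A-\beta(x)\|_{U^w}\leq\delta^{2^{-w}}=\rho.$$
Also $|\beta(x)-\beta_j|\leq\gamma/8$. By Lemma \ref{lemma_cs}, the inner average in (\ref{eq_local}) has absolute value at most $(2w)^w\rho+\gamma/8$.

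When $x$ is not good, that average has absolute value at most $1$. Since $\gamma\leq\rho$, we conclude that
$$|\Lambda|\leq\eps+\frac\gamma4+\frac\gamma8+(2w)^w\rho\leq2(2w)^w\rho.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The probability that all $d$ forms take values in $C$ is $\E\prod_\psi1_C(\psi({\bf s}))$. Replace the factors one at a time by the constants $\beta_j$ of their lines. By Lemma \ref{lemma_count}, each replacement changes the expectation by at most $2(2w)^w\rho$. By (c), the probability is therefore at least
$$(2r)^{-d}-2d(2w)^w\rho\geq r^{-2d}-r^{1+d+w^2-2dw^2}\geq\tfrac12r^{-2d}.$$
The last step uses $3d+w^2+2\leq2dw^2$, which holds for $d,w\geq2$.

Two distinct forms differ in the coefficient of some $s_l$. Once the other variables are fixed, they agree for at most one value of $s_l$, so they agree with probability at most $1/\ell$. Since $\ell>1/\rho\geq r^{8d}$, we have $d^2/\ell<\frac12r^{-2d}$. Hence for some ${\bf s}$ the forms take distinct values, all of them in $C$.
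\end{proof}

\section{Applications to systems of equations}\label{section_rado}

We recall Rado's criterion.

\begin{theorem}[Rado \cite{Rado}]\label{thm_rado}
Let $A$ be an integer matrix with columns $a_1,\dots,a_n$. The system $A{\bf x}={\bf0}$ is partition regular over $\N$ if and only if there is a partition $[n]=I_1\cup\dots\cup I_m$ into nonempty sets such that, for each $t\in[m]$,
\begin{equation}\label{eq_columns}
\sum_{i\in I_t}a_i=\sum_{i\in I_1\cup\dots\cup I_{t-1}}\lambda_{ti}a_i
\end{equation}
for some rational numbers $\lambda_{ti}$. For $t=1$ the right side is ${\bf0}$.
\end{theorem}

The passage from this condition to a shape is Deuber's. We repeat it in order to keep track of the size and height.

\begin{proof}[Proof of Theorem \ref{thm_introrado}]
Let $I_1,\dots,I_m$ be given by Theorem \ref{thm_rado}, and put $B=(nh)^n$. For each $t\geq2$, solve (\ref{eq_columns}) by Cramer's rule, using a maximal independent family of the earlier columns. The resulting $\lambda_{ti}$ have a common denominator in $[B]$, and the corresponding numerators have absolute value at most $B$. Let $c$ be the product of these denominators over all $t\geq2$. Then $c$ and all the $c\lambda_{ti}$ are integers of absolute value at most $B^n$.

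Again by Cramer's rule, the rational kernel of $A$ has a basis of at most $n$ integer vectors with entries of absolute value at most $B$. Consider their combinations with coefficients in $[n^2]$. If $x_i=x_j$ does not hold on the whole kernel, it holds for at most a proportion $n^{-2}$ of these combinations. So some combination ${\bf z}$ has $z_i\neq z_j$ for all such pairs. Its entries have absolute value at most $n^3B\leq B^{n+1}$.

For $i\in I_t$ define the form
$$x_i({\bf s})=z_is_0-\sum_{u>t}c\lambda_{ui}\,s_{m+1-u}+cs_{m+1-t}.$$
By (\ref{eq_columns}), for every ${\bf s}$,
$$\sum_{i=1}^nx_i({\bf s})a_i=s_0A{\bf z}+c\sum_{u=1}^ms_{m+1-u}\Big(\sum_{i\in I_u}a_i-\sum_{i\in I_1\cup\dots\cup I_{u-1}}\lambda_{ui}a_i\Big)={\bf0}.$$
The forms $x_i$, together with $cs_0$, are the forms of a linear shape of size at most $n+1$. By Lemma \ref{lemma_complexity} its complexity is at most $n$. Its height $H$ is at most $B^{n+1}$, so $2H\leq(2h)^{2n^3}$. Since
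$$2n^3\exp\Big(r^{(n+1)^22^{2^{n+10}}}\Big)\leq\exp\Big(r^{2^{2^{n+11}}}\Big),$$
Theorem \ref{thm_main} applies and yields a monochromatic solution in $[N]$. If $z_i\neq z_j$, then $x_i$ and $x_j$ are distinct forms, and so they take distinct values.
\end{proof}

Three of the five exponentials in Theorem \ref{thm_introfolkman} come from the value of $\gamma$ in Theorem \ref{thm_gowers}, so a stronger local inverse theorem would lower the height. Our proof also depends on the supply of long progressions in $\Z$, which has no direct counterpart for unions of sets.

\begin{problem}
Is $F(k,2)\leq\exp\exp(Ck)$ for some constant $C$? Does the disjoint unions theorem hold with a bound of fixed tower height?
\end{problem}

\end{document}
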